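\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\FOg}{\mathbf{FOg}}
\newcommand{\GOg}{G_{\mathrm{Og}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}\newtheorem{dfn}[thr]{Definition}
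\theoremstyle{remark}\newtheorem{rmk}[thr]{Remark}
\numberwithin{equation}{section}

\title{Hilbert irreducibility for the filtered Ogus realisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a specialisation theorem for the filtered Ogus realisation: in any family of varieties over a number field, the Ogus group of a fibre contains the connected monodromy group, outside a very sparse set of algebraic points. It follows that the Ogus conjecture holds for all powers of $100\%$ of the hypersurfaces of any given dimension and degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $K$. At almost every place $v$, comparison with crystalline cohomology puts a semilinear Frobenius $\phi_v$ on $H^*_\dR(X/K)\otimes K_v$. We call $\alpha\in H^{2j}_\dR(X/K)$ an \emph{Ogus class} if
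\[
\phi_v(\alpha)=p_v^{\,j}\,\alpha\qquad\text{for almost all }v,
\]
where $p_v$ is the residue characteristic. The Ogus conjecture (\cite[\S4]{Ogu82}, \cite[\S7.4]{And04}) predicts that every Ogus class is a rational combination of classes of algebraic cycles. It is known for divisors on abelian varieties, by work of Bost \cite{Bos01} and Andr\'e, and its analogue for $1$-motives is proved in \cite{ABVB17}. Ogus \cite{Ogu82} and Tang \cite{Tan18} showed that Ogus classes are Hodge classes for Fermat hypersurfaces and for several kinds of abelian varieties. Chiarellotto, Lazda and Mazzari \cite{CLM} constructed a realisation of mixed motives in the filtered Ogus category $\FOg(K)$, and proved the conjecture for K3 surfaces. All of these cases come from abelian varieties and tori.

For other realisations one gets beyond abelian motives by specialisation. Hilbert's irreducibility theorem shows that most fibres of a family have no more Tate classes than the generic one (Serre \cite[\S10.6]{Ser97}, Terasoma \cite{Ter85}). Recently Baldi--Binyamini--Urbanik \cite{BBU26} obtained density theorems of this kind for Hodge classes and for period relations of bounded degree. Ogus classes present two further difficulties. First, eigenvalues of Frobenius do not detect them: if the primitive cohomology of a surface has odd rank, then $\phi_v^2$ has $p_v^2$ as an eigenvalue on it at almost every place of degree one, and the whole question is whether the eigenvectors come from one algebraic vector. Second, no finite set of places gives any information, because the places omitted from the definition depend on the class, with no known bound.

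The purpose of this paper is to prove the specialisation theorem for the Ogus realisation. Let $S$ be a smooth quasi-projective $K$-variety. Let $V$ be the $i$-th cohomology of a smooth projective family over $S$, or more generally of a good family of pairs (\S\ref{ssec:fam}; every family of pairs is good over a dense open set). At $s\in S(\Qbar)$ we have an object $V_s$ of $\FOg(K(s))$, with Tannaka group $\GOg(V_s)$. If $s$ is a smooth point of a subvariety $Z\subset S$, we also have the connected algebraic monodromy group $G_{Z,s}$ of $V|_Z$. We call $s$ \emph{exceptional} if $G_{S,s}\not\subset\GOg(V_s)$. The \emph{size} of $s$ is the larger of $[K(s):\Q]$ and the \emph{logarithmic} height of $s$.

\begin{thr}\label{thr:main}
There is a constant $C$ with the following property. For every $B\geq2$ there are irreducible closed subvarieties $Z_1,\dots,Z_k\subset S$, with $\sum\deg Z_j\leq B^C$, such that every $s\in S(\Qbar)$ of size at most $B$ is a smooth point of some $Z_j$ for which
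\[
G_{Z_j,s}\subset\GOg(V_s).
\]
In particular, the exceptional points of size at most $B$ lie in a nowhere dense closed subset of degree at most $B^C$.
\end{thr}

Thus a curve has $O((\log H)^C)$ exceptional rational points of multiplicative height at most $H$. A power of $B$ is unavoidable, as CM points on a modular curve show.

The proof is a transcendence argument which uses all the primes in a long interval at once. The main observation is that the congruence $t^p\equiv s \pmod p$ holds on the whole $(p-1)$-th infinitesimal neighbourhood of a $\Z_p$-point $s$. The Frobenius matrix modulo $p^m$ has degree $O(mp)$ in the coordinates $t$, but on such neighbourhoods this can be traded for degree $O(m)$ in the coordinates of the centre $s$, uniformly in $p$. This use of Fermat's congruence recalls Stepanov's method \cite{Ste69}. The outline of the argument is that of the Schneider--Lang--Bombieri theorem \cite{Bom70,Wal77}, and the idea of treating the coefficients of a relation as new variables goes back to Chudnovsky's graded Pad\'e approximations \cite{Chu84}. Congruences at all primes in an interval are also played against a height bound in recent work of Matsusaka \cite{Mat26} and Bachmann \cite{Bac26} on finite zeta values.

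As an application we obtain the Ogus conjecture for almost all hypersurfaces. Fix $n,d\geq1$. Let $\mathcal{F}(H)$ be the set of forms of degree $d$ in $n+2$ variables whose coefficients lie in $\calO_K$ and have all their conjugates bounded by $H$. Write $X_f\subset\PP^{n+1}_K$ for the hypersurface defined by $f$, and $b$ for the primitive middle Betti number of a smooth one.

\begin{thr}\label{thr:hyp}
\begin{enumerate}
\item The proportion of $f\in\mathcal{F}(H)$ such that $X_f$ is smooth and the Ogus conjecture holds for all powers $X_f^k$, in every codimension, tends to $1$ as $H\to\infty$.
\item For all $f\in\mathcal{F}(H)$ outside a proportion $O((\log H)^CH^{-[K:\Q]})$, the variety $X_f$ is smooth and the Ogus conjecture holds for $X_f^k$ over \emph{every} finite extension of $K$. Here $k$ is arbitrary if $n$ is odd, and $k<b$ if $n$ is even.
\end{enumerate}
\end{thr}

The restriction $k<b$ comes from the determinant class, a Hodge class which is not known to be algebraic. We also prove the conjecture for divisors on the non-exceptional fibres of many other families (Corollary~\ref{crl:div}), and a bounded degree form of Rosen's period conjecture for almost all hypersurfaces (Theorem~\ref{thr:per}). The method does not decide whether a given fibre is exceptional, and the Ogus conjecture in general remains open.

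\subsection{Notations and conventions}

Number fields are subfields of $\Qbar\subset\C$, and places are finite. A place $v$ of $L$ has \emph{degree one} if $L_v=\Q_{p_v}$. The \emph{lower density} of a set $\mathcal{P}$ of such places is
\[
\liminf_{x\to\infty}\ \frac1x\sum_{v\in\mathcal{P},\ p_v\leq x}\log p_v .
\]
By the prime ideal theorem, the set of all of them has density $1$. We write $h$ for the absolute logarithmic Weil height; the height of a tuple $(a_1,\dots,a_k)$ is that of $(1:a_1:\dots:a_k)$. Varieties are reduced and quasi-projective, and the degree of a subvariety of projective space is the sum of the degrees of the geometric components of its closure. We use multi-index notation, and $t^p=(t_1^p,\dots,t_N^p)$. The letter $C$ denotes constants, which may change from line to line. They depend only on the family, on the chosen coordinates and bases, and on the integer $e$ of \S\ref{sec:aux}.

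\section{The Ogus group}\label{sec:group}

An object $M$ of $\FOg(L)$ is a finite dimensional $L$-vector space $M_\dR$, with a semilinear bijection $\phi_v$ of $M_\dR\otimes L_v$ for almost all $v$, and with a weight filtration \cite[\S2]{CLM}. Its subobjects are the subspaces of $M_\dR$ which are stable under almost all $\phi_v$. A \emph{tensor construction} on $M$ is a finite direct sum of objects $M^{\otimes a}\otimes(M^\vee)^{\otimes a'}$.

\begin{dfn}
The \emph{Ogus group} $\GOg(M)\subset\GL(M_\dR)$ is the stabiliser of all subobjects of all tensor constructions on $M$.
\end{dfn}

This is the Tannaka group of $M$ for the fibre functor $M\mapsto M_\dR$.

\begin{lmm}\label{lmm:ogus}
\begin{enumerate}
\item For almost all $v$ of degree one, $\phi_v\in\GOg(M)(L_v)$.
\item The identity component of $\GOg(M)$ is unchanged by finite extension of $L$.
\end{enumerate}
\end{lmm}

\begin{proof}
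Finitely many subobjects suffice to define $\GOg(M)$, which gives (1). For (2) it is enough to take $L'/L$ Galois, of degree $k$, and to show that $\GOg(M)^\circ$ stabilises any subobject $W\subset M'_{L'}$, where $M'$ is a tensor construction on $M$. The Galois conjugates of $W$ are again subobjects. The forms of degree $k$ vanishing on all of them make up a Galois stable subobject of $\Sym^k(M'_{L'})^\vee$, which therefore descends to $L$. So $\GOg(M)$ preserves the zero locus of these forms, which is the union of the conjugates of $W$, and its identity component preserves each of them.
\end{proof}

\subsection{Families and monodromy}\label{ssec:fam}

The group $H^i_\FOg(X,Y)$ is defined in \cite[\S4]{CLM} by resolving $Y\to X$ by a morphism of truncated simplicial SNCD pairs, that is, of smooth proper varieties with simple normal crossings divisors. Fix $i$. We call a morphism $Y\to X$ of $S$-varieties a \emph{good family of pairs} if it has such a resolution by projective \emph{relative} SNCD pairs over $S$. A smooth projective family, with $Y$ empty, is good. By spreading out from the generic points, every family is good over a dense open subset of $S$.

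The $i$-th relative logarithmic de Rham cohomology of the resolution is a vector bundle $V$ on $S$ with an integrable, regular singular connection \cite{Del70}. Its fibre $V_s$ underlies $H^i_\FOg(X_s,Y_s)$. If $s$ is a smooth point of a $K$-subvariety $Z\subset S$, we let $G_{Z,s}$ be the identity component of the Zariski closure of the monodromy, based at $s$, of $V$ on the smooth locus of $Z(\C)$. It does not change if we shrink $Z$ or pass to a finite \'etale cover. We will use two standard facts.
\begin{enumerate}
\item $G_{Z,s}$ is a $K(s)$-subgroup of $\GL(V_s)$. Indeed, by regularity it is the identity component of the differential Galois group, whose formation commutes with extension of scalars \cite[\S1]{Kat87}.
\item $G_{Z,s}$ is generated by unipotent elements over $\C$. Indeed, it preserves the weight filtration, and acts on the associated graded through a semisimple group \cite[4.2.9]{Del71}.
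\end{enumerate}

The second fact lets us detect exceptional points by equations of bounded degree.

\begin{lmm}\label{lmm:degree}
For every $r$ there is an integer $e$ with the following property. Let $G,G'\subset\GL_{r}$ be closed subgroups over $L$, with $G$ connected and generated by unipotent elements, and $G\not\subset G'$. Then there are polynomials $Q,\chi$ over $L$ in the matrix entries, of degree at most $e$, such that $\chi$ is a character of $G'$ and
\[
Q(1)=0,\qquad Q|_G\neq0,\qquad Q(gg')=\chi(g')Q(g)\quad\text{for }g\in\GL_r,\ g'\in G'.
\]
\end{lmm}

\begin{proof}
We use a theorem of Hrushovski, in the form given in \cite[Theorem 3.1, Lemma 5.2]{AMP22}: over $\Qbar$, the group $G'$ lies in a group $G''$ which has the same unipotent elements and is defined by equations of degree at most $e_0=(4r)^{3r^2}$. Thus $G\not\subset G''$.

Let $\GL_r$ act by right translation on the space $W$ of polynomials of degree at most $e_0$, and let $W_0\subset W$ consist of those vanishing on $G'$. The stabiliser of $W_0$ contains $G'$. It is contained in the zero locus of $W_0$, hence in $G''$. So a generator $\omega$ of the line $\det W_0\subset\bigwedge^{\dim W_0}W$ is an eigenvector for $G'$ but not for $G$. Choose $L$-linear forms $\lambda,\lambda'$ such that $\lambda(\omega)=0$, $\lambda'(\omega)=1$, and $\lambda$ does not vanish on $G\omega$. Then take $Q(g)=\lambda(g\omega)$, $\chi(g)=\lambda'(g\omega)$ and $e=e_0\dim W$.
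\end{proof}

\section{Frobenius in families}\label{sec:frob}

In this section and the next we suppose that the family is \emph{standard}, meaning that $K=\Q$, that $S=\{\delta\neq0\}\subset\A^N$ for some $\delta\in\Z[t]=\Z[t_1,\dots,t_N]$, and that $V$ is free. We fix a basis of $V$ and let $r$ be its rank. Our aim is to bound the complexity of Frobenius uniformly in $p$.

Parallel transport from $u$ to $t$, and its inverse, are given by series
\[
\Pi(t,u)=\sum_jA_j(u)\frac{(t-u)^j}{j!},\qquad \Pi(t,u)^{-1}=\sum_jA'_j(u)\frac{(t-u)^j}{j!},
\]
where $\partial^j\eta=A_j\eta$ for horizontal sections $\eta$. Replacing $\delta$ by an integer multiple of a power, we may assume that $\delta A_j$ has entries in $\Z[t]$ when $|j|=1$. Induction on $|j|$ then shows that
\begin{equation}\label{eq:A}
\begin{gathered}
\delta^{|j|}A_j\ \text{ and }\ \delta^{|j|}A'_j\ \text{ have entries in }\Z[t],\\
\text{of degree at most }C|j|\text{ and with coefficients at most }C^{|j|}j!.
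\end{gathered}
\end{equation}
If $p$ is odd, both series converge when $t$ and $u$ are congruent modulo $p$, and their terms with $|j|\geq2m$ then vanish modulo $p^m$. Let $R_p$ be the $p$-adic completion of $\Z[t,1/\delta]$.

\begin{prp}\label{prp:frob}
There are positive integers $n_0,n_1,C$ and, for almost all $p$, a matrix $\Phi\in M_r(R_p)$ such that:
\begin{enumerate}
\item $\Phi(t)\Pi(t^p,u^p)=\Pi(t,u)\Phi(u)$, and $p^{n_0}\Phi^{-1}\in M_r(R_p)$;
\item if $s\in S(L)$, then for almost all $v$ of degree one the Frobenius of $V_s\otimes L_v$ is $\phi_v=\Phi(s)\Pi(s^p,s)$, where $p=p_v$;
\item for all $m\geq1$, the matrix $\delta^{n_1mp}\Phi$ is congruent modulo $p^m$ to a matrix of polynomials of degree at most $Cmp$.
\end{enumerate}
\end{prp}

On curves, sharper bounds of type (3) are due to Kedlaya and Tuitman \cite{KT12}.

\begin{proof}
Spread out the resolution, inverting enough primes that all its logarithmic de Rham cohomology modules are locally free. By \cite[Theorem 6.4]{Kat89}, $V\otimes R_p$ is the log crystalline cohomology of its reduction modulo $p$. Let $\Phi$ be the matrix of Frobenius for the lift $t\mapsto t^p$. The identity in (1) says that Frobenius is horizontal. On the cohomology of a single pair of relative dimension $k$, Frobenius is invertible up to $p^k$ \cite[Proposition 2.24]{HK94}; the spectral sequence of the resolution then gives $n_0$. Part (2) is crystalline base change, together with the comparison between log crystalline and rigid cohomology \cite{Shi02,Nak12}.

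For (3), let $D$ be an irreducible component of $\PP^N\setminus S$. We claim that $\Phi$ modulo $p^m$ has a pole of order at most $Cmp$ along $D$.

Only the face maps are needed to compute cohomology, so we may view the resolution as a finite diagram without oriented cycles. We extend its terms, one at a time, to smooth projective varieties over $\PP^N$ with simple normal crossings boundary: take any projective model, pass to the closure of the graph of the outgoing arrows, and resolve singularities. By generic smoothness, this diagram is log smooth over an affine open set $U\subset\PP^N$ meeting $D$. We may suppose that $U$ has \'etale coordinates $z_1,\dots,z_N$ with $U\setminus S=U\cap D=\{z_1=0\}$.

Spread out again, so that the logarithmic de Rham cohomology modules of the diagram over $U$ are flat over $\Z$. They are coherent. Hence the image in $V$ of the $i$-th one lies between $z_1^a$ and $z_1^{-a}$ times the $\calO_U$-span of our basis, for some $a$ independent of $p$. The Frobenius lift $\tau:z\mapsto z^p$ on the $p$-adic completion of $U$ respects the log structure. So, by \cite[Theorem 6.4]{Kat89} again, the $\tau$-linear Frobenius preserves this image modulo every $p^m$. Its matrix $\Phi_\tau$ therefore has a pole of order at most $a(p+1)$. The two lifts are related by
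\[
\Phi=\Phi_\tau\,\Pi(t^p,\tau(t))^{-1}=\Phi_\tau\sum_j\tau(A'_j)\,\frac{(t^p-\tau(t))^j}{j!}.
\]
Here $\tau(A_j')$ has a pole of order at most $Cp|j|$, by \eqref{eq:A}, and $(t_k^p-\tau(t_k))/p$ has a pole of order at most $p$. Only the terms with $|j|<2m$ survive modulo $p^m$, and the claim follows.

Thus, for suitable $n_1$, the entries of $\delta^{n_1mp}\Phi$ are sections of $\calO(Cmp)$ on an open subset of $\PP^N_{\Z/p^m}$ whose complement has codimension at least two. Such sections extend, since $\PP^N_{\Z/p^m}$ is Cohen--Macaulay.
\end{proof}

Note that $\phi_v$ and $p^{n_0}\phi_v^{-1}$ are integral for almost all $v$ of degree one, by (1) and (2). Next we restrict to infinitesimal neighbourhoods of points.

\begin{crl}\label{crl:psi}
Let $m\geq1$. For almost all $p$ there are $\epsilon\in\Z[t,u]$ and $\Psi\in M_r(\Z[t,u])$, of degree at most $Cmp$ in $t$ and at most $Cm$ in $u$, with the following property. Let $s\in S(L)$. For almost all $v$ of degree one, with $p=p_v$ and
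\[
J=\Z_p[t]/(t_1-s_1,\dots,t_N-s_N)^p,
\]
we have $\epsilon(t,s)\in J^\times$, $\Pi(t,s)\in\GL_r(J)$, and
\[
t^p\equiv s \pmod{pJ},\qquad \Psi(t,s)\equiv\epsilon(t,s)\,\Pi(t,s)\,\phi_v\pmod{p^mJ}.
\]
\end{crl}

\begin{proof}
In $J/pJ$ we have $t_k^p=s_k^p+(t_k-s_k)^p=s_k$. The matrices $\Pi(t,s)^{\pm1}$ are integral, because $j!$ is a unit when $|j|<p$. By Proposition~\ref{prp:frob},
\[
\Phi(t)\Pi(t^p,s)=\Phi(t)\Pi(t^p,s^p)\Pi(s^p,s)=\Pi(t,s)\phi_v .
\]
Take $p>2m$ and $\epsilon=\delta(t)^{n_1mp}\delta(u)^{2m}$. Let $\Psi$ be a lift of the reduction modulo $p^m$ of $\epsilon\,\Phi(t)\sum_{|j|<2m}A_j(u)(t^p-u)^j/j!$. The degree bounds come from \eqref{eq:A} and Proposition~\ref{prp:frob}(3).
\end{proof}

Finally we need to know that horizontal sections are $G$-functions. This is well known (cf.\ \cite[Ch.~V]{And89}), and we include the short proof of the version that we use.

\begin{lmm}\label{lmm:G}
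For $s\in S(\Qbar)$ and $T\geq2$, the entries of the matrices $A'_j(s)/j!$ with $|j|<T$ form a tuple of height at most $C(h(s)+1)T$.
\end{lmm}

\begin{proof}
By \eqref{eq:A} it suffices to show that the polynomials $\delta^{|j|}A'_j/j!$, $|j|<T$, have a common denominator at most $C^T$. Primes $p\geq T$ do not occur in it, and any fixed prime contributes at most $p^T$. So let $p<T$ be a prime as in Proposition~\ref{prp:frob}, and let $q=p^k$ be its least power with $q\geq T$. Put $\Phi_k(t)=\Phi(t)\Phi(t^p)\cdots\Phi(t^{q/p})$. Then
\[
\Pi(t,u)^{-1}=\Phi_k(u)\,\Pi(t^q,u^q)^{-1}\,\Phi_k(t)^{-1}.
\]
Up to terms of order $T$ in $t-u$ we have $t^q\equiv u^q\pmod p$, so the middle factor is integral to that order. Hence $p$ contributes at most $q^{n_0}\leq T^{2n_0}$. As there are $O(T/\log T)$ primes below $T$, we are done.
\end{proof}

\section{Relations among Frobenius matrices}\label{sec:aux}

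This section contains the main step (Theorem~\ref{thr:key}). We keep the standard family of \S\ref{sec:frob}, and fix an integer $e\geq1$. Let $\Xi$ be an $r\times r$ matrix of indeterminates.

Let $G\subset\GL_r$ be a connected group over $L$, and $v$ a place of degree one. Write $\calO(G)_v$ for the coordinate ring of the closure of $G$ in $\GL_r$ over $\Z_{p_v}$. It is torsion free, and for almost all $v$ its reduction modulo $p_v$ is a domain. For a regular function $f$ on $G_{L_v}$, we let $\ord_vf$ be the supremum of the integers $c$ with $f\in p_v^c\calO(G)_v$.

\begin{dfn}\label{dfn:special}
Let $Z\subset\A^N_\Q$ be an irreducible closed subvariety and let $B\geq2$. A smooth point $s\in(Z\cap S)(\Qbar)$ with $h(s)\leq B$ is \emph{$B$-special} on $Z$ if there exist
\begin{itemize}
\item a number field $L_s\supset\Q(s)$ of degree at most $B$ over $\Q$;
\item a polynomial $Q_s\in L_s[\Xi]$ of degree at most $e$;
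\item a set $\mathcal{P}_s$ of degree one places of $L_s$, of lower density at least $1/B$,
\end{itemize}
such that for all $v\in\mathcal{P}_s$ we have $Q_s(\phi_v)=0$, while the function $g\mapsto Q_s(g\phi_v)$ on $G_{Z,s}$ has $\ord_v\leq B$.
\end{dfn}

The last condition is a quantitative way of saying that the relation does not persist under monodromy. Nothing is assumed about the height of $Q_s$, or about the size of the first element of $\mathcal{P}_s$.

\begin{thr}\label{thr:key}
Let $Z$ have dimension $d\geq1$ and degree $\Delta$. Then its $B$-special points lie on a hypersurface over $\Q$, of degree at most $(B\Delta)^C$, which does not contain $Z$. The constant $C$ is independent of $Z$ and $B$.
\end{thr}

Put $\beta=B\Delta$, and call a set \emph{negligible} if it lies on a hypersurface over $\Q$, of degree at most $\beta^C$, not containing $Z$. Let $\Sigma$ be the set of $B$-special points. It is finite by Northcott's theorem, and we fix $L_s,Q_s,\mathcal{P}_s$ for each $s\in\Sigma$. The parameter $T$ below will tend to infinity after everything else has been chosen.

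\subsection{Local coordinates}

\begin{lmm}\label{lmm:coord}
After removing a negligible set from $\Sigma$ and renumbering the coordinates, the following holds at each $s\in\Sigma$. The functions $x_k=t_k-s_k$, $k\leq d$, are local coordinates on $Z$, and the resulting parametrisation $t(x)\in\Q(s)[[x]]^N$ is integral at almost all places. The coefficients of order less than $T$ of all the series $(t(x)-s)^j$ form a tuple of height at most $\beta^CT$.
\end{lmm}

\begin{proof}
Let $I$ be the space of polynomials of degree at most $\Delta$ vanishing on $Z$. Their differentials span the conormal space at every smooth point of $Z$, as one sees from general projections to $\A^{d+1}$ \cite[proof of Theorem 1]{Mum70}. We may assume that every polynomial over $\Q$ of degree at most $\Delta$ vanishing on $\Sigma$ lies in $I$, since otherwise $\Sigma$ is negligible. Then $I$ is cut out by at most $\binom{\Delta+N}{N}$ linear equations of height at most $\Delta B$, namely vanishing at conjugates of points of $\Sigma$. By Cramer's rule its reduced echelon basis has height at most $\beta^C$.

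Choose $N-d$ elements of this basis with a Jacobian minor which is non-zero on $Z$, say the minor for $t_{d+1},\dots,t_N$. Remove the zeros of this minor from $\Sigma$. At a remaining point $s$, put $\xi=(t_k-s_k)_{k>d}$. The chosen equations can be rewritten as
\[
\xi=\Gamma(x,\xi),
\]
where $\Gamma$ is a polynomial map of height at most $\beta^C$, with $\Gamma(0,0)=0$ and $\partial_\xi\Gamma(0,0)=0$. By induction, a coefficient of order $k$ of the solution $\xi(x)$ is a polynomial of degree less than $2k$ in the coefficients of $\Gamma$, with non-negative integer coefficients. Hence the coefficients of order $k$ of $(t(x)-s)^j$ are such polynomials, of degree at most $2k$. The sum of their integer coefficients is at most $C^k$. Indeed, it is bounded by the corresponding coefficient for the power series $\Gamma$ in which every permitted monomial has coefficient $1$, and for that $\Gamma$ the solution is holomorphic and bounded by $1$ on a polydisc depending only on $N$. The lemma follows.
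\end{proof}

\subsection{Transporting the relations}

Introduce variables $u=(u_1,\dots,u_N)$, and variables $y=(y_\alpha)$ indexed by the monomials $\Xi^\alpha$ of degree at most $e$. For $s\in\Sigma$, define $y_{s,\alpha}\in\calO(G_{Z,s})_{L_s}[[x]]$ by
\begin{equation}\label{eq:y}
Q_s\bigl(g\,\Pi(t(x),s)^{-1}\,\Xi\bigr)=\sum_\alpha y_{s,\alpha}(x,g)\,\Xi^\alpha .
\end{equation}
Let $F=\Q(Z)$, and consider the homomorphism
\[
\ev_s:F[u,y]\to\Frac L_s[[x]],\qquad t\mapsto t(x),\quad u\mapsto s,\quad y\mapsto y_s(x,1).
\]
We also apply $\ev_s$ to elements of $\Q[t,u,y]$. Analytic continuation along a loop multiplies $\Pi^{-1}$ on the left by an element of the monodromy group. Hence, for $P\in\Q[t,u,y]$,
\begin{equation}\label{eq:mon}
\ev_s(P)=0\quad\Longrightarrow\quad P\bigl(t(x),s,y_s(x,g)\bigr)=0\ \text{ identically on }G_{Z,s}.
\end{equation}

Differentiating \eqref{eq:y} shows that $y_s$ satisfies a linear differential system, which is regular on $S$ and does not depend on $s$ or $Q_s$. We use this system, and the rule $\partial_ku=0$, to extend the derivations $\partial_k=\partial/\partial t_k$ of $F$, for $k\leq d$, to $F[u,y]$. They preserve $\calO_{Z,s}[u,y]$, and $\ev_s\circ\,\partial_k=(\partial/\partial x_k)\circ\ev_s$ for all $s\in\Sigma$.

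Put $C_0=2eC+N$, with $C$ an integer as in Corollary~\ref{crl:psi}, and let
\[
\calE_m=\{P\in F[u,y]:\ \deg_uP\leq C_0m^2,\ \deg_yP\leq m\}.
\]
This space is stable under the $\partial_k$, and $\dim_F\calE_m\leq m^C$ for $m\geq2$. We say that $P\in\Z[t,u,y]$ has \emph{type} $(m,T)$ if it satisfies the same bounds in $u$ and $y$, and $\deg_tP\leq mT$.

\subsection{The auxiliary polynomial}

\begin{prp}\label{prp:aux}
For every non-empty $\Sigma'\subset\Sigma$ there is an integer $m\leq\beta^C$ with the following property. For all large $T$ there is a polynomial $P$ of type $(m,T)$ such that $\ev_s(P)$ vanishes to order at least $T$ for every $s\in\Sigma'$, and is non-zero for some $s\in\Sigma'$.
\end{prp}

\begin{proof}
Let $\kappa\geq2$ be an integer, to be chosen at the end of the proof; until then no constant depends on it. We will use the primes $p$ with $T<p\leq\kappa T$. Since $T$ is large, they avoid all the finite sets of bad places attached to $m$ and to the points of $\Sigma'$.

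\emph{Step 1: choice of $m$.} Let $\calN=\bigcap_{s\in\Sigma'}\ker\ev_s$ and $\rho(m)=\dim_F\calE_m/(\calE_m\cap\calN)$, so that $1\leq\rho(m)\leq m^C$. Let $2^a$ be the least power of two which is at least $\kappa^{N+1}$. The $a$ ratios $\rho(2^{j+1})/\rho(2^j)$, for $a\leq j<2a$, have product at most $4^{aC}$. So there is an $m$ with
\begin{equation}\label{eq:m}
\kappa^{N+1}\leq m\leq4\kappa^{2N+2},\qquad\rho(2m)\leq C\rho(m).
\end{equation}

The polynomial functions on $Z$ of degree at most $D$ form a space of dimension asymptotic to $\Delta D^d/d!$. Choose $\rho(m)$ monomials in $u,y$ which give a basis of $\calE_m$ modulo $\calN$, and multiply them by a maximal set of monomials in $t$, of degree at most $mT$, which are independent on $Z$. The products span a lattice $\Omega$ of polynomials of type $(m,T)$, no non-zero element of which maps into $\calN$. Its rank is
\[
\gamma_0=(1+o(1))\,\rho(m)\,\Delta\,(mT)^d/d!.
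\]
On the other hand, the polynomials of type $(2m,\kappa T)$, taken modulo $\calN$, form a free abelian group of rank
\[
\gamma\leq(1+o(1))\,\rho(2m)\,\Delta\,(2m\kappa T)^d/d!.
\]
To see this, identify $\calE_{2m}/(\calE_{2m}\cap\calN)$ with $F^{\rho(2m)}$ in such a way that the finitely many monomials in $u,y$ have coordinates in $\Q[Z]$. By \eqref{eq:m} we get $\gamma\leq C\kappa^d\gamma_0$ for large $T$.

\emph{Step 2: the estimate at one prime.} Fix $p$, and let $(s,v)$ run over all pairs with $s\in\Sigma'$ and $v\in\mathcal{P}_s$ above $p$. Put
\[
\mathcal{A}=\prod_{(s,v)}\calO(G_{Z,s})_v[x]\big/\bigl(p^m,(x)^T\bigr),\qquad
\mathcal{J}=\prod_{(s,v)}\Z_p[x]\big/\bigl(p^m,(x)^T\bigr).
\]
As $T<p$, the substitution $(t,u,y)\mapsto(t(x),s,y_s(x,g))$, followed by $g\mapsto1$, defines homomorphisms
\[
\Z[t,u,y]\longrightarrow\mathcal{A}\longrightarrow\mathcal{J}.
\]
By \eqref{eq:mon}, the first of these kills every polynomial which maps into $\calN$. Let $\lambda_p$ be the length of the image of $\Omega$ in $\mathcal{J}$. We claim that
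\begin{equation}\label{eq:len}
\lambda_p\leq(B+1)\gamma .
\end{equation}
The point is that there is no factor $m$ on the right, although we work modulo $p^m$.

Put $w_k=t_k^p-u_k$. By Corollary~\ref{crl:psi}, $w_k$ maps into $p\mathcal{A}$. For $0\leq l\leq m$, let $E_l\subset\mathcal{A}$ be the subgroup generated by the images of the products
\[
t^i\,w^j\,u^{j'}y^{j''}\quad\text{with}\quad 0\leq i_1,\dots,i_N<p,\quad |j'|\leq C_0m^2+m+lC_0m,\quad|j''|\leq m+l,
\]
and $j$ arbitrary. Substituting $t_k^p=u_k+w_k$ shows that $\Omega$ maps into $E_0$. The products with $|j|\geq m$ map to zero, and the others have type $(2m,\kappa T)$, because $m\geq N$. Hence each $E_l$ can be generated by $\gamma$ elements, and in particular $\len E_m\leq m\gamma$.

Now take $\epsilon$ and $\Psi$ from Corollary~\ref{crl:psi}, and put
\[
\Lambda=\sum_\alpha y_\alpha\,\epsilon^{e-|\alpha|}\,\Psi^\alpha\in\Z[t,u,y].
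\]
This polynomial is linear in $y$, and has degree at most $eCmp$ in $t$ and $eCm$ in $u$. Multiply one of the products above by $\Lambda$ and substitute $t_k^p=u_k+w_k$ again. The exponent of $u$ goes up by at most $2eCm+N\leq C_0m$. Therefore
\[
\Lambda E_l\subset E_{l+1}\qquad(l<m).
\]
By \eqref{eq:y} and Corollary~\ref{crl:psi}, the $(s,v)$-component of the image of $\Lambda$ in $\mathcal{A}$ is a unit times $Q_s(g\phi_v)$. This has two consequences. First, $\Lambda$ maps to zero in $\mathcal{J}$. Second, $Q_s(g\phi_v)$ is $p^c$ times a function whose reduction is not a zero divisor, with $c\leq B$, and so the kernel of $\Lambda$ on $\mathcal{A}$ is killed by $p^B$. The kernel of $\Lambda$ on $E_l$ thus has length at most $B\gamma$. The image of $\Omega$ in $\mathcal{J}$ is a subquotient of $E_{l+1}/\Lambda E_l$, so
\[
\lambda_p\leq\len E_{l+1}-\len E_l+B\gamma .
\]
Summing over $0\leq l<m$ gives $m\lambda_p\leq m\gamma+mB\gamma$, which is \eqref{eq:len}.

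\emph{Step 3: all primes together.} The elements of $\Omega$ which map to zero in $\mathcal{J}$ for every $p$ in $(T,\kappa T]$ form a subgroup of index at most
\[
\prod_pp^{\lambda_p}\leq\exp\bigl(2(B+1)\gamma\kappa T\bigr).
\]
By the box principle, this subgroup contains a non-zero $P$ whose coefficients have logarithmic size at most
\[
2(B+1)\kappa T\gamma/\gamma_0\leq CB\kappa^{d+1}T\leq CBmT.
\]
Since $P\in\Omega$ is non-zero, $\ev_s(P)\neq0$ for some $s\in\Sigma'$.

\emph{Step 4: the product formula.} Let $s\in\Sigma'$, and let $\theta\in L_s$ be a coefficient of $\ev_s(P)$ of order less than $T$. By Lemmas~\ref{lmm:G} and~\ref{lmm:coord}, the coefficients of order less than $T$ of the series $y_{s,\alpha}(x,1)$ form a tuple of height at most $\beta^CT$, once $T$ is large enough to absorb the height of $Q_s$. Expand each monomial in $t$ in powers of $t-s$. Then $\theta$ is a sum of $\exp(o(T))$ terms, each of which is a product of
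\begin{itemize}
\item a coefficient of $P$ and an integer at most $2^{mT}$;
\item a monomial in $s$ of degree at most $mT+C_0m^2$;
\item one coefficient of order less than $T$ of some $(t(x)-s)^j$;
\item at most $m$ coefficients of order less than $T$ of the $y_{s,\alpha}(x,1)$.
\end{itemize}
Estimating at each absolute value of $L_s$, we get $h(\theta)\leq\beta^{C_1}mT$ for large $T$, with $C_1$ independent of $\kappa$.

On the other hand, $\theta$ is divisible by $p_v^m$ at every $v\in\mathcal{P}_s$ with $T<p_v\leq\kappa T$. For large $T$, the sum of $\log p_v$ over these places is at least $(\kappa/B-2)T$. If $\theta\neq0$, the product formula gives
\[
m(\kappa/B-2)T\leq[L_s:\Q]\,h(\theta)\leq B\beta^{C_1}mT.
\]
This is false for $\kappa=\lceil B(B\beta^{C_1}+3)\rceil$. With this choice $\theta=0$, and $m\leq\beta^C$ by \eqref{eq:m}.
\end{proof}

\subsection{A zero estimate}

The next lemma is a version of Shidlovskii's Wronskian argument. We will use the following theorem of Waldschmidt and Skoda (\cite{Wal77,Sko77}; it also follows from \cite{ELS01}). If a non-zero polynomial of degree $D$ vanishes to order at least $T$ at every point of a finite subset of $\C^d$, then that subset lies on a hypersurface of degree at most $dD/T$.

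\begin{lmm}\label{lmm:zero}
Fix $m$, and put $\mu=\dim_F\calE_m$. Let $T$ be large and let $P$ have type $(m,T)$. Then the points $s\in\Sigma$ for which $\ev_s(P)$ is non-zero and vanishes to order at least $T$ lie on a hypersurface over $\Q$, of degree at most $2d\Delta\mu m$, which does not contain $Z$.
\end{lmm}

\begin{proof}
Choose a non-zero $q\in\Q[Z]$ such that the derivations $q\partial_k$ preserve $\Q[Z][u,y]$. Let $\mathcal{M}\subset\calE_m$ be the smallest $F$-subspace which contains $P$ and is stable under the $\partial_k$. It has a basis $P_1,\dots,P_\nu$, each element of which is obtained by applying fewer than $\mu$ of the operators $q\partial_k$ to $P$. Let $\Theta\in\Q[Z]$ be a non-zero maximal minor of the matrix of the $P_j$ in the monomial basis of $\calE_m$. It has degree at most $\mu mT+O(1)$, where the error is independent of $P$ and $T$.

Let $s$ be as in the statement, and put $\mathcal{M}_s=\mathcal{M}\cap\calO_{Z,s}[u,y]$. The quotient of $\calE_m\cap\calO_{Z,s}[u,y]$ by $\mathcal{M}_s$ carries a connection, so it is free, and $\mathcal{M}_s$ is a direct summand. The image of the linear form $\ev_s$ on $\mathcal{M}_s\otimes L_s[[x]]$ is a non-zero ideal stable under differentiation, hence the unit ideal. So $\ev_s$ is the first coordinate in some basis of this free module. As each $\ev_s(P_j)$ vanishes to order at least $T-\mu$, so does $P_1\wedge\dots\wedge P_\nu$, and therefore so does $\Theta$.

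A general linear projection $\pi:Z\to\A^d_\Q$ is finite of degree $\Delta$, is \'etale at the points of $\Sigma$, and satisfies $|t|=O(1+|\pi(t)|)$ on $Z(\C)$. The norm of $\Theta$ along $\pi$ is thus a non-zero polynomial of degree at most $\Delta\deg\Theta$. Its pullback to $Z$ is divisible by $\Theta$, so it vanishes to order at least $T-\mu$ at the points $\pi(s)$ and at their conjugates. By Waldschmidt--Skoda, for large $T$ these points lie on a hypersurface of degree at most $2d\Delta\mu m$. Since they form a Galois stable set, we may take it to be defined over $\Q$. Its pullback by $\pi$ is the required hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:key}]
Let $\bar m\leq\beta^C$ be the bound for $m$ in Proposition~\ref{prp:aux}. Start with $\Sigma'=\Sigma$. Take $P$ as in that proposition, and remove from $\Sigma'$ the points at which $\ev_s(P)\neq0$. By Lemma~\ref{lmm:zero} they form a negligible set. This strictly enlarges the space $\calE_{\bar m}\cap\bigcap_{s\in\Sigma'}\ker\ev_s$, which now contains $P$. So after at most $\dim_F\calE_{\bar m}\leq\beta^C$ repetitions the set $\Sigma'$ is empty. The union of all the hypersurfaces used has degree at most $\beta^C$, and does not contain $Z$ because $Z$ is irreducible.
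\end{proof}

\section{Specialisation of the Ogus group}\label{sec:spec}

\begin{proof}[Proof of Theorem~\ref{thr:main}]
Suppose first that the family is standard. Take $e$ from Lemma~\ref{lmm:degree}; we may assume that $B\geq n_0e$. Let $Z\subset\A^N_\Q$ be irreducible, of degree $\Delta$ and positive dimension. Let $s$ be a smooth point of $Z\cap S$, of size at most $B$, with $G_{Z,s}\not\subset\GOg(V_s)$. Apply Lemma~\ref{lmm:degree} to these two groups over $\Q(s)$. By Lemma~\ref{lmm:ogus}(1), for almost all $v$ of degree one we have
\[
Q(\phi_v)=0,\qquad Q(g\phi_v)=\chi(\phi_v)Q(g).
\]
For almost all $v$, the non-zero function $Q|_{G_{Z,s}}$ has $\ord_v=0$. Moreover $\chi(\phi_v)^{-1}=\chi(\phi_v^{-1})$ has valuation at least $-n_0e$, since $p^{n_0}\phi_v^{-1}$ is integral. So $s$ is $B$-special on $Z$.

The singular locus of $Z$ is contained in the zero set of a Jacobian minor of degree at most $N\Delta$, as in Lemma~\ref{lmm:coord}. Theorem~\ref{thr:key} therefore gives a hypersurface of degree at most $(B\Delta)^C$, not containing $Z$, outside which every point of $Z\cap S$ of size at most $B$ is smooth and satisfies $G_{Z,s}\subset\GOg(V_s)$. By B\'ezout's theorem, its intersection with $Z$ has degree at most $\Delta(B\Delta)^C$.

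Start with $Z=\A^N$, and repeat this construction on each irreducible component of the intersection which meets $S$. After at most $N$ rounds we reach dimension zero, where $G_{Z,s}$ is trivial. The varieties which have appeared have total degree at most $B^C$, and their intersections with $S$ are the required $Z_j$.

In general, regard $S$ as a variety over $\Q$. It has a finite stratification in which each stratum $S'$ of positive dimension has a finite \'etale map $\pi$ onto a principal open subset of some $\A^N_\Q$, with $\pi_*V$ free. Composing with $\pi$ gives a standard family, with cohomology $\pi_*V$. If $s\in S'(\Qbar)$ has size at most $B$, then $\pi(s)$ has size at most $CB$. So $\pi(s)$ is a smooth point of one of the varieties $Z$ found above, with $G_{Z,\pi(s)}\subset\GOg((\pi_*V)_{\pi(s)})$.

Over $K(s)$, the object $V_s$ is a direct summand of $(\pi_*V)_{\pi(s)}$. By Lemma~\ref{lmm:ogus}(2), the group $G_{Z,\pi(s)}$ stabilises all subobjects of all tensor constructions on $V_s$. It acts on $V_s$ through $G_{\pi^{-1}Z,s}$, which is therefore contained in $\GOg(V_s)$. Since $\deg\pi^{-1}Z\leq C\deg Z$, it remains only to take the closures of the components of the varieties $\pi^{-1}Z$, together with the zero-dimensional strata.

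Finally, an exceptional point must lie on one of those $Z_j$ which are not components of $S$.
\end{proof}

\begin{crl}\label{crl:inv}
Let $s$ be non-exceptional and let $L/K(s)$ be finite. Then every subobject in $\FOg(L)$ of a tensor construction on $V_s\otimes L$ is stable under $G_{S,s}$. Subobjects of rank one are fixed pointwise.
\end{crl}

\begin{proof}
The first claim is Lemma~\ref{lmm:ogus}(2). The second holds because a group generated by unipotent elements has no non-trivial character.
\end{proof}

\begin{rmk}
For mixed motives this is a non-vanishing statement. If a step $W$ of the weight filtration of $V_s$ has no $G_{S,s}$-stable complement, and $s$ is non-exceptional, then the extension $0\to W\to V_s\to V_s/W\to0$ does not split in $\FOg(L)$ for any $L$.
\end{rmk}

\section{The Ogus conjecture for almost all hypersurfaces}\label{sec:hyp}

Classes of algebraic cycles are Ogus classes \cite{BO83,GM87}. The following standard remark takes care of questions of rationality.

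\begin{lmm}\label{lmm:rat}
Let $X$ be smooth and projective over $L$. An Ogus class which lies in the $\C$-span of the classes of cycles on $X_{\Qbar}$ is a rational combination of classes of cycles on $X$.
\end{lmm}

\begin{proof}
Over a finite Galois extension $L'/L$ we can write the class as $\sum c_j[W_j]$, with $c_j\in L'$ and with the $[W_j]$ linearly independent. Applying $\phi_v$ shows that $c_j$ is fixed by the absolute Frobenius at almost all places of $L'$. So $c_j\in\Q$, by Chebotarev's theorem. Now average over the Galois group.
\end{proof}

We can now extend the theorem of \cite[\S6]{CLM} on K3 surfaces to most members of many families, with no restriction on $h^{2,0}$.

\begin{crl}\label{crl:div}
Let $X\to S$ be smooth and projective, and let $s$ be non-exceptional for $H^2$. Suppose that the classes in $H^2(X_s(\C),\Q)$ with finite monodromy orbit are all of type $(1,1)$. Then
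\[
c_{1,\FOg}:\Pic(X_{s,L})\otimes\Q\to\Hom_{\FOg(L)}\bigl(L,H^2_\FOg(X_{s,L})(1)\bigr)
\]
is surjective for every finite extension $L/K(s)$.
\end{crl}

\begin{proof}
By Corollary~\ref{crl:inv}, an Ogus class lies in the $\C$-span of the rational classes with finite orbit. Apply the Lefschetz $(1,1)$-theorem and Lemma~\ref{lmm:rat}.
\end{proof}

From now on $S\subset\A^N$ is the space of non-singular forms of degree $d$ in $n+2$ variables, and $V$ is the $n$-th cohomology of the universal hypersurface. Write $M_f$ for the primitive part of $V_f$. Suppose that
\begin{equation}\label{eq:big}
d\geq3\quad\text{and}\quad(n,d)\neq(2,3).
\end{equation}
Then $G_{S,f}$ is $\mathrm{Sp}(M_f)$ if $n$ is odd and $\mathrm{SO}(M_f)$ if $n$ is even (\cite[\S4.4]{Del80}, \cite{Bea86}). In the second case the full monodromy group contains reflections.

For large $H$, the elements of $\mathcal{F}(H)$ have size at most $\log H$. Each coefficient ranges over a set with $\gg H^{[K:\Q]}$ elements. Hence a hypersurface of degree $D$ in $\A^N$ contains a proportion $O(DH^{-[K:\Q]})$ of $\mathcal{F}(H)$.

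\begin{proof}[Proof of Theorem~\ref{thr:hyp}]
If \eqref{eq:big} fails, then the cohomology of a smooth $X_f$ is spanned by cycles over $\Qbar$, and Lemma~\ref{lmm:rat} applies. So assume \eqref{eq:big}. By Theorem~\ref{thr:main}, the singular and exceptional forms make up a proportion $O((\log H)^CH^{-[K:\Q]})$ of $\mathcal{F}(H)$. Let $f$ be one of the others.

The cohomology of $X_f$ is the direct sum of $M_f$ and the lines spanned by the powers of the hyperplane class. By the K\"unneth formula, it is therefore enough to consider Ogus classes $\alpha\in M_f^{\otimes a}\otimes L$ with $a\leq k$. By Corollary~\ref{crl:inv}, $\alpha$ is fixed by $G_{S,f}$.

By classical invariant theory, the invariants of $\mathrm{Sp}(M_f)$ or $\mathrm{O}(M_f)$ in $M_f^{\otimes a}$ are spanned by the permutations of the tensor powers of the element of $M_f^{\otimes2}$ dual to the intersection form. These classes are algebraic, since that element is, up to sign, the primitive component of the diagonal. For $a<b$, the groups $\mathrm{SO}(M_f)$ and $\mathrm{O}(M_f)$ have the same invariants. With Lemma~\ref{lmm:rat}, this proves (2), and also (1) when $n$ is odd.

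Now let $n$ be even and $L=K$. The determinant of the primitive $\ell$-adic cohomology, twisted by $n/2$, defines a double cover of $S$. It is geometrically irreducible, because the monodromy contains reflections. So this determinant is a non-trivial character of $\mathrm{Gal}(\Qbar/K)$ for all $f$ outside a thin set, and thin sets have density zero \cite[\S13.1]{Ser97}. For such an $f$, Chebotarev's theorem and \cite{KM74} give infinitely many $v$ of degree one at which $p_v^{-n/2}\phi_v\in\mathrm{O}(M_f)$ has determinant $-1$. Almost all of these elements fix $\alpha$. Hence $\alpha$ is fixed by the whole of $\mathrm{O}(M_f)$, and we conclude as before.
\end{proof}

Rosen's sequential period conjecture \cite{Ros18} goes beyond the Ogus conjecture. It predicts that the Frobenius matrices satisfy no polynomial relation other than those defining the motivic Galois group. For a general hypersurface satisfying \eqref{eq:big}, this is the group $\widetilde G_f$ of similitudes of $M_f$. Theorem~\ref{thr:key} applies to arbitrary relations, and gives the following.

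\begin{thr}\label{thr:per}
Assume \eqref{eq:big}, and fix $e\geq1$. For all $f\in\mathcal{F}(H)$ outside a proportion $O((\log H)^CH^{-[K:\Q]})$, the following holds. Let $Q$ be a polynomial function over $K$ on $\mathrm{End}(M_f)$, of degree at most $e$, which is non-zero on every geometric component of $\widetilde G_f$. Then the places of degree one with $Q(\phi_v)=0$ have lower density less than $1/\log H$.
\end{thr}

\begin{proof}
Shrink $S$ so that the family is standard, and apply Theorem~\ref{thr:key} with $Z=\A^N$ and $B=\log H\geq ne$. It is enough to show that the function $\psi(g)=Q(g\phi_v)$ on $G=G_{S,f}$ has $c=\ord_v\psi\leq ne$, for almost all $v$ of degree one. In what follows we discard finitely many $v$, put $p=p_v$, and extend scalars to $\Q_p(\sqrt p)$.

The matrix $\phi_v$ is integral and multiplies the intersection form by $p^n$, so $p^n\phi_v^{-1}$ is integral. We have $p^{-n/2}\phi_v\in G\sigma$, where $\sigma$ is either $1$ or a fixed reflection defined over $K$. Then $g_0=p^{n/2}\sigma\phi_v^{-1}$ lies in $G$, and $p^{n/2}g_0$ is integral. If $Q_j$ are the homogeneous parts of $Q$, then
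\[
\psi(gg_0)=\sum_{j\leq e}p^{nj/2}\,Q_j(g\sigma).
\]
As $\mathbb{G}_mG\sigma$ is a component of $\widetilde G_f$, the functions $Q_j(g\sigma)$ are not all zero on $G$, and the non-zero ones have $\ord_v=0$. So $\psi(gg_0)$ has $\ord_v\leq ne/2$.

Now choose monomials which form a basis of the restrictions to $G$ of the polynomials of degree at most $e$. They remain independent modulo almost all $v$. Hence $\psi$ is the restriction of $p^c$ times an integral polynomial of degree at most $e$, and $\psi(gg_0)$ has $\ord_v\geq c-ne/2$. It follows that $c\leq ne$.
\end{proof}

\end{document}
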